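\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{propD}{Proposition D}
\theoremstyle{definition}
\newtheorem{nt}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\D}{\Delta}
\newcommand{\rat}{\dashrightarrow}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\length}{length}

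\title[Rigidity of conic bundles]
{On the birational rigidity of conic bundles with $3K_S+\Delta$ ample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\to S$ be a three-dimensional Mori conic bundle over a smooth surface,
whose discriminant $\D$ has at most double points. We prove that $X$ is
birationally rigid if $3K_S+\D$ is ample; the classical criterion of Sarkisov
asks for $4K_S+\D$ to be effective. The result holds over every field of
characteristic zero and equivariantly for every finite group, with no generality
assumption. It fails if $\D$ is allowed to have triple points. The proof
compares two estimates for the number of anticanonical sections on a conic
bundle from which a Sarkisov link starts.
\end{abstract}

\maketitle

\section*{Introduction}

The basic rigidity result for conic bundles is due to
Sarkisov~\cite{Sa80},~\cite{Sa82}. In the form given in~\cite{Co00}
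and~\cite{Pr18}, it says that a standard conic bundle $X\to S$ with discriminant
$\D$ has no other Mori fiber structure as soon as $|4K_S+\D|\ne\emptyset$. The
coefficient~4 comes from the formula $\pi_*K_X^2\equiv-(4K_S+\D)$, and it has
long been expected that the natural coefficient is~3. This is suggested by
Iskovskikh's results on conic bundle surfaces over non-closed fields~\cite{Is96};
see also the discussion in~\cite{Co00}. For $S=\P^2$, where Sarkisov's theorem
requires $\deg\D\ge12$, the expectation was formulated by Brown, Corti and
Zucconi~\cite[Conjecture~18]{BCZ}, who also constructed non-rigid examples with
small discriminant. Among recent works, Prokhorov and Shokurov~\cite{PS} use the
Sarkisov program to study conic bundles outside a birationally bounded class,
and Cavenaghi, Katzarkov, Pomerleano and Zhang~\cite{CKPZ} prove Shokurov's
criterion, which involves $2K_S+\D$ and concerns rationality rather than
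rigidity. Over the real numbers, Sarkisov's method was applied to geometrically
rational threefolds by Benoist and Pirutka~\cite{BP}. We refer to~\cite{Pr18}
for a survey of the subject.

In this paper we prove rigidity under the assumption that $3K_S+\D$ is ample.
The base is an arbitrary smooth projective surface, the total space may be
singular, and the ground field and the finite group of symmetries are arbitrary.
In particular, the theorem applies to threefolds that are geometrically
rational, and to finite subgroups of $\Bir(\P^3)$. We do not treat the
borderline case in which $3K_S+\D$ is only nef, such as plane discriminants of
degree~9.

By the equivariant Sarkisov program, it suffices to understand the links that do
not preserve the conic bundle structure. Those that take place over a curve turn
out to be Bertini involutions. For a link over a point, we first show that the
base of the conic bundle is a plane or a quadric. The difficulty is then that
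the link may begin with an unknown sequence of inverse flips. We do not classify
these. We observe instead that the first one bounds the total increase of
$(-K)^3$, and that it contributes enough to $H^1(-K)$ to make up for this
increase. The outcome is a lower bound for $h^0(-K)$, which contradicts an upper
bound read off from the equation of the conic bundle.

The use of a weak Fano model in the middle of a link is taken from~\cite{BCZ}
and~\cite{SC}. Smooth weak Fano conic bundles, which correspond to the case
without inverse flips, were studied in~\cite{JPR}. We also rely on the theorem
of Mori and Prokhorov~\cite{MP} on the singularities of the base.

The results are stated in Section~1. Section~2 fixes the notation, and Section~3
collects preliminary material. In Section~4 we determine the bases over which a
non-square link could occur. The two estimates are proved in Section~5, and the
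proofs are completed in Section~6.

\section{The main results}

\subsection{Rigidity}

Let $k$ be a field of characteristic zero and $G$ a finite group, possibly
trivial. A \emph{Mori fiber space} is a $G$-equivariant contraction
$\pi:X\to S$ of projective varieties over $k$, with $\dim S<\dim X$, such that
$X$ is terminal, its $G$-invariant Weil divisors are $\Q$-Cartier, $-K_X$ is
$\pi$-ample, and the invariant relative Picard number is~1. We call it a
\emph{conic bundle} if $\dim X=3$ and $\dim S=2$. Its \emph{discriminant} $\D$
is the reduced divisor of $S$ over which the fibers are singular.

A birational map between conic bundles is \emph{square} if it induces a
birational map of the bases. A conic bundle $X/S$ is \emph{birationally
superrigid} if every $G$-equivariant birational map from $X$ to a Mori fiber
space is a square map to a conic bundle. It is \emph{birationally rigid} if this
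holds after composing with an element of the group $\Bir^G(X)$ of equivariant
birational self-maps.

\begin{thmA}
Let $X/S$ be a conic bundle such that $S$ is smooth, the discriminant $\D$ has
multiplicity at most~$2$ at every geometric point, and $3K_S+\D$ is ample. Then
$X/S$ is birationally rigid.
\end{thmA}

The assumptions say that $(S,\frac13\D)$ is a terminal pair with ample log
canonical class. The first two hold whenever $X$ is smooth, so the theorem
covers all standard conic bundles with $3K_S+\D$ ample.

\begin{thmB}
Let $X/S$ be as in Theorem~A. Then $X/S$ is birationally superrigid, except
possibly when $S$ is geometrically a $\P^1$-bundle over a curve and $\D$ has
degree~$7$ on the fibers. In all cases, $\Bir^G(X)$ is generated by square maps
and by the Bertini involutions of fibrations in del Pezzo surfaces of degree~$1$
on conic bundles square birational to $X/S$.
\end{thmB}

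\begin{rmk}
Under these assumptions, $4K_S+\D$ fails to be nef exactly when $S$ is
geometrically a plane and $\deg\D\in\{10,11\}$, or $S$ is a $\P^1$-bundle as in
Theorem~B. These are the cases that lie beyond Sarkisov's method.
\end{rmk}

\subsection{Geometrically rational threefolds}

Let $F(u_0,u_1,u_2)$ be an absolutely irreducible form of even degree $d$ that
defines a curve with at most double points. For $a\in k^*$, consider the
threefold
$$
X_{a,F}=\{x^2-ay^2=F(u_0,u_1,u_2)\,z^2\}
$$
in the $\P^2$-bundle over $\P^2$ in which $x/z$ and $y/z$ have degree $d/2$. It
is rational over $k(\sqrt a)$.

\begin{corC}
Assume that $d\ge10$.
\begin{enumerate}
\item[C1.] If $a$ is not a square in $k$, then $X_{a,F}/\P^2$ is birationally
superrigid over $k$. In particular, $X_{a,F}$ is not $k$-rational.
\item[C2.] Let $k=\C$. Let $G\subset\GL_3(\C)$ be a finite group that fixes $F$
and acts faithfully on $\P^2$, and let $G$ act on $y$ through a non-trivial
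character $G\to\{\pm1\}$. Then $X_{1,F}/\P^2$ is $G$-birationally superrigid. In
particular, the resulting subgroup of $\Bir(\P^3)$ is not linearizable.
\end{enumerate}
\end{corC}

The degree $d=10$ is the one that Sarkisov's criterion does not reach;
compare~\cite{BP} for the case $k=\R$.

\subsection{Triple points}

The bound on the multiplicities in Theorem~A cannot be relaxed, even for $k=\C$
and $G$ trivial.

\begin{propD}
There is a complex conic bundle over $\P^2$ whose discriminant has degree~$10$
and at most triple points, and whose total space is also a Mori fiber space over
$\P^1$.
\end{propD}

\section{Notation and conventions}

We follow the terminology of~\cite{KM}. From now on, all varieties are viewed
over an algebraic closure $\bar k$, together with the action of
$\Gamma=G\times\operatorname{Gal}(\bar k/k)$. \emph{Invariant} means
$\Gamma$-invariant, and $\rho$ denotes the rank of the invariant part of the
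(relative) N\'eron--Severi group. Contractions, resolutions and birational maps
are equivariant. Points, curves, divisors and sections are not assumed to be
invariant unless we say so.

A divisor and its strict transform under a map that is an isomorphism in
codimension one are denoted by the same letter. A $\Q$-divisor is \emph{mobile}
if some positive multiple moves without fixed components. Projective bundles
parametrize quotients. We use the Kawamata--Viehweg theorem in the following
form~\cite{KMM}: if $f:Y\to Z$ is projective, $Y$ is klt, and $B$ is a
$\Q$-Cartier Weil divisor with $B-K_Y$ nef and big over $Z$, then
$R^if_*\O_Y(B)=0$ for $i>0$.

\section{Conic bundles and links}

\subsection{The Sarkisov program}

We recall the following result of~\cite{Co95} and~\cite{HM}. For the version
with a finite group and a non-closed field, see~\cite{SC} and~\cite{Pr21}.

\begin{thm}\label{sarkisov}
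Every birational map between three-dimensional Mori fiber spaces is a
composition of Sarkisov links. A link from $X'/S'$ to $X''/S''$ is a birational
map over a variety $T$ onto which both $S'$ and $S''$ contract. For links of
types I and II, $T=S'$. For links of types III and IV, $\rho(S'/T)=1$ and there
is a sequence
$$
X'=X_0\rat X_1\rat\dots\rat X_l
$$
over $T$ with the following properties.
\begin{enumerate}
\item[1.] Each $X_j$ is klt, its invariant divisors are $\Q$-Cartier, and
$\rho(X_j/T)=2$.
\item[2.] Each step is given by two small extremal contractions
$X_j\to Z_j\leftarrow X_{j+1}$, and the ample cones of the $X_j$ over $T$ are
consecutive chambers.
\item[3.] The remaining extremal ray of $X_l$ is $K$-negative. Its contraction
is either a divisorial contraction onto $X''$ or the fibration $X''\to S''$.
\end{enumerate}
\end{thm}

Let $\pi':X'\to S'$ be a conic bundle. A link from $X'/S'$ with $\dim T=2$ is
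square. Hence a non-square link has type III or IV, and $\dim T\le1$.

\begin{nt}\label{nt-link}
Given a non-square link, we put $A=-K_{X'}$. We denote by $H$ both a Cartier
divisor on $S'$ that is ample over $T$ and has invariant class, and its
pull-back to $X'$.
\end{nt}

\begin{lem}\label{walls}
There are rational numbers $\lambda_0>\dots>\lambda_l$, with $\lambda_l<0$, such
that $A+sH$ is ample over $T$ on $X_j$ exactly when
$\lambda_j<s<\lambda_{j-1}$, where $\lambda_{-1}=+\infty$. If $j<l$ and
$\lambda_j>0$, then $A$ is ample over $Z_j$ on $X_{j+1}$.
\end{lem}

\begin{proof}
The invariant classes over $T$ are spanned by $A$ and $H$. A class that is nef
over $T$ on some $X_j$ has non-negative degree on a general fiber of $\pi'$, and
$-H$ is not pseudoeffective over $T$. So every such class is a multiple of $H$
or of some $A+sH$, and this gives the numbers $\lambda_j$.

Let $C\subset X_j$ be a curve contracted at the wall $s=\lambda_j$. Then
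$H\cdot C>0$ and $K_{X_j}\cdot C=\lambda_jH\cdot C$. For $j=l$ we get
$\lambda_l<0$. For a curve $C\subset X_{j+1}$ contracted at the same wall, we
have $H\cdot C<0$ and $A\cdot C=-\lambda_jH\cdot C$, which gives the last
assertion.
\end{proof}

In particular, for small rational $\epsilon>0$, each of $A\pm\epsilon H$ is
ample over $T$ on one of the $X_j$. If $T$ is a point, it follows that
\begin{equation}\label{mobile}
A-\epsilon H\ \text{ is mobile, and }\ A\ \text{ is big.}
\end{equation}

\subsection{The discriminant}

Let $\pi:X\to S$ be any conic bundle. An invariant divisor on $X$ that does not
dominate $S$ is numerically trivial over $S$, so it is the pull-back of a
$\Q$-divisor. This has two consequences. First, all fibers of $\pi$ are curves.
Therefore $S$ has only Du Val singularities~\cite{MP}, and outside a finite
subset of $S$ the morphism $\pi$ is a flat family of conics with smooth total
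space (see~\cite[\S3]{Pr18}). Second, if the preimage of a component $D$ of $\D$
is reducible, then its two components are exchanged by the stabilizer of $D$ in
$\Gamma$.

The next lemma is well known when $\Gamma$ is trivial.

\begin{lem}\label{disc}
\begin{enumerate}
\item[1.] If $\D\ne0$, then $\pi$ has no invariant rational section.
\item[2.] Let $X/S\rat X'/S'$ be a square map, and let $D\subset S$ and
$D'\subset S'$ be prime divisors that correspond to each other. Then
$D\subset\D$ if and only if $D'\subset\D'$.
\end{enumerate}
\end{lem}

\begin{proof}
The closure of an invariant section would be numerically equivalent to
$-\frac12K_X$ over $S$. It would then have degree $\frac12$ on a component of a
general singular fiber, along which $X$ is smooth. This proves the first part.

Suppose that $D\subset\D$ and $D'\not\subset\D'$. Let $w$ be the valuation
defined by the preimage of $D'$, and let $Z$ be its center on $X$. Then $Z$
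dominates $D$, and $w$ takes the value~1 on a local equation of $D$. Hence
$\pi^*D$ is smooth at the generic point of $Z$. Moreover, $\bar k(D)$ is
algebraically closed in the residue field of $w$, so the general fiber of
$Z\to D$ is irreducible. It therefore lies on exactly one of the two lines of
the corresponding conic. Thus $\pi^{-1}(D)$ is reducible, and $Z$ singles out
one of its components. This is impossible, since $w$ is fixed by the stabilizer
of $D$.
\end{proof}

\subsection{The equation of a conic bundle}\label{equation}

Since $\pi$ is equidimensional, the sheaves $\EE_m=\pi_*\O_X(-mK_X)$ are
reflexive. By vanishing, $\chi(\EE_m)=\chi(X,-mK_X)$ for $m\ge0$. Put
$\EE=\EE_1$. Outside a finite subset of $S$, the threefold $X$ is the divisor in
$\P(\EE)$ defined by a quadratic form
$$
q\in H^0\bigl(S^2\EE\otimes\O_S(B)\bigr),\qquad B=-c_1(\EE)-K_S,
$$
and $\det q$ is an equation of $\D$ (see~\cite[\S3]{Pr18}). Hence
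\begin{equation}\label{c1}
c_1(\EE)=-(3K_S+\D),\qquad K_X^2\cdot\pi^*L=-(4K_S+\D)\cdot L
\end{equation}
for every divisor $L$ on $S$.

Near a smooth point $p\in S$, the sheaf $\EE$ is free and $q$ extends across
$p$. The sheaf
$$
\FF_m=\operatorname{coker}\bigl(q:S^{m-2}\EE\otimes\O_S(-B)\to S^m\EE\bigr)
$$
is locally free where $q\ne0$ and has projective dimension at most~1. So it is
torsion free, with reflexive hull $\EE_m$. We set
$$
\gamma_p=\limsup_{m\to\infty}\ \frac{6}{m^3}\length_p(\EE_m/\FF_m).
$$
If $q(p)\ne0$, then $\gamma_p=0$. This is the case whenever $\D$ has
multiplicity at most~2 at $p$. At a point of type $A_1$, we make the same
definitions on the smooth local double cover.

\begin{lem}\label{gamma}
Let $u,v$ be local coordinates at $p$, with weights $e\ge1$ and $1$. Suppose
that
$$
q=uQ_1+v^eQ_2+(\text{terms of weight}>e),
$$
where $Q_1,Q_2$ are linearly independent quadratic forms with constant
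coefficients. Put $\delta=2$ if they are coprime, and $\delta=1$ otherwise. Then
$\gamma_p\le e/\delta$.
\end{lem}

\begin{proof}
Let $V_m$ be the space of ternary forms of degree $m$, and let
$I=H^2_p(\O_S)=\bigoplus_{i,j\ge1}\bar k\,u^{-i}v^{-j}$. Then
$$
(\EE_m/\FF_m)_p=H^1_p(\FF_m)=\ker(q:I\otimes V_{m-2}\to I\otimes V_m).
$$
Passing to terms of lowest weight, we see that the dimension of this kernel is
at most that of the kernel of $uQ_1+v^eQ_2$. As a module over $\bar k[u,v^e]$,
the space $I$ is a sum of $e$ copies of the analogous module. So we may assume
that $e=1$ and $q=uQ_1+vQ_2$.

Dividing $q$ by the greatest common divisor of $Q_1$ and $Q_2$ does not change
the kernel. The quotient defines an integral surface
$\Sigma\subset\P^1\times\P^2$, the graph of a pencil of curves of degree
$\delta$. We have $I=\bigoplus_{j\ge1}H^1(\P^1,\O(-j-1))$, and the ideal
sequence of $\Sigma$ identifies the kernel with
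$$
\bigoplus_{j\ge1}H^0\bigl(\Sigma,\O(-j,m-2+\delta)\bigr).
$$
The projection $\Sigma\to\P^2$ is an isomorphism over the complement of a finite
set, and there $\O(1,0)\cong\O_{\P^2}(\delta)$. So the $j$-th summand has
dimension at most $h^0(\O_{\P^2}(m-\delta j))$. The sum of these numbers is
$m^3/6\delta+O(m^2)$.
\end{proof}

\begin{lem}\label{RR}
Assume that $S$ is a plane, a smooth quadric, or a quadric cone. Define $\ell$
by
$$
\chi(X,-K_X)=\tfrac12(-K_X)^3+3-\ell.
$$
If $S$ is a cone, let $r$ be the number of eigenvalues $-1$ of the covering
involution on the fiber of $\EE$ over the vertex; otherwise put $r=0$. Then
$$
\ell\le\frac r4+\frac12\sum_p\gamma_p.
$$
\end{lem}

\begin{proof}
We view the cone as the smooth orbifold $\P(1,1,2)$, on which $\EE$ is a vector
bundle. For a vector bundle $\mathcal V$ on $S$ we have
$$
\chi(\mathcal V)=\int\ch(\mathcal V)\td(S)+\frac\tau8,
$$
where $\tau$ is the trace of the involution on the fiber over the vertex, and
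$\tau=0$ if $S$ is smooth. On the cone, this follows from the formula
$\chi(\O(m))=m^2/4+m+7/8+(-1)^m/8$, because every bundle has a finite resolution
by sums of line bundles.

Let $c_i=c_i(\EE)$, and let $\xi$ be the tautological class of $\P(\EE)$. Put
$$
v_0=\xi^3\cdot(2\xi+B)=c_1^2-2c_2-c_1\cdot K_S.
$$
The formula above, applied to $\EE$ and to $\O_S$, gives
$\chi(\EE)=v_0/2+3-r/4$. Applied to the resolution of $\FF_m$, it gives
$\chi(\FF_m)=v_0m^3/6+O(m^2)$. The difference $\chi(\EE_m)-\chi(\FF_m)$ is at
most the sum of the lengths that define the $\gamma_p$; at the vertex only the
invariant part contributes. Letting $m$ grow, we get
$(-K_X)^3\le v_0+\sum\gamma_p$, and the lemma follows.
\end{proof}

\section{The base of a non-square link}

In this section and the next, $X/S$ is as in Theorem~A and $N=3K_S+\D$. We fix a
conic bundle $\pi':X'\to S'$ that is square birational to $X/S$, with
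discriminant $\D'$, and a non-square link from $X'/S'$ over $T$.

Let $g:W\to S$ and $h:W\to S'$ be a common resolution. Write $g$ as a sequence
of blowups of points, and let $E_j$ be the total transforms of the exceptional
curves. If $\D_W$ is the strict transform of $\D$, then
\begin{equation}\label{pullback}
K_W=g^*K_S+\sum E_j,\qquad \D_W=g^*\D-\sum\mu_jE_j,\qquad 0\le\mu_j\le2.
\end{equation}
By Lemma~\ref{disc}, we have $h_*\D_W\le\D'$.

\subsection{Links over a curve}

\begin{prop}\label{curve}
Suppose that $T$ is a curve. Then $S$ is a $\P^1$-bundle over $T$, and $\D$ has
degree~$7$ on its fibers. The generic fiber of $X'\to T$ is a del Pezzo surface
of degree~$1$, and the composition of the link with its Bertini involution is
square.
\end{prop}

\begin{proof}
The varieties $X_j$ have the same geometric generic fiber $Y$ over $T$, and $Y$
is smooth. By Lemma~\ref{walls}, both divisors $A\pm\epsilon H$ are ample on
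$Y$, so $Y$ is a del Pezzo surface. In particular, a general fiber $F$ of
$W\to T$ is rational. Since $K_Y^2=8-\D'\cdot h(F)>0$, we have
$$
\D_W\cdot F\le\D'\cdot h(F)\le7.
$$
Write $F=g^*F_0-\sum m_jE_j$ with $m_j\ge0$. By~\eqref{pullback},
$$
1\ge(3K_W+\D_W)\cdot F=N\cdot F_0+\sum(3-\mu_j)m_j.
$$
As $N$ is ample, this forces $N\cdot F_0=1$, $m_j=0$ for all $j$, and
$K_Y^2=1$. So $W\to T$ descends to $S$. The fibers of $S\to T$ have degree~1
with respect to $N$, hence are reduced and irreducible.

The rest is the classical description of links between conic bundles of
degree~1 (see~\cite{Is96}). The Bertini involution $\beta$ of $Y$ is canonical,
so it defines an element of $\Bir^G(X')$. If $f$ is the class of a fiber of
$\pi'$ on $Y$, then $\beta^*f=-4K_Y-f$. Both $f$ and $\beta^*f$ are nef of
square zero, so they span the nef cone in the plane generated by $K_Y$ and $f$.

The class $A+\lambda_lH$ defines the last contraction of the link. It is nef on
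$Y$, and we claim that it is not ample there. This is clear for a fibration. For
a divisorial contraction, the exceptional divisor has non-zero invariant class
over $T$. Since $A$ and $H$ are independent on $Y$, this divisor meets $Y$,
which proves the claim. Thus $(A+\lambda_lH)|_Y$ is proportional to $\beta^*f$.
The last contraction is therefore a conic bundle, given by $\pi'\circ\beta$ over
the generic point of $T$.
\end{proof}

\subsection{Links over a point}

We denote by $C_0$ and $f$ a minimal section and a fiber of the Hirzebruch
surface $\F_n$.

\begin{prop}\label{bases}
Suppose that $T$ is a point. Then $S\rat S'$ is a morphism, $\D'$ is the image
of $\D$, and one of the following holds:
\begin{enumerate}
\item[1.] $S=S'=\P^2$ and $\deg\D=10$;
\item[2.] $S=S'=\P^2$ and $\deg\D=11$;
\item[3.] $S=S'=\P^1\times\P^1$, the rulings are exchanged by $\Gamma$, and $\D$
has bidegree $(7,7)$;
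\item[4.] $S=\F_1$, $S'=\P^2$, and $\D\sim7C_0+11f$;
\item[5.] $S=\F_2$, $S'$ is the quadric cone, and $\D\sim7C_0+15f$.
\end{enumerate}
\end{prop}

\begin{proof}
By~\eqref{mobile} we have $(A-\epsilon H)^2\cdot H\ge0$, hence $A^2\cdot H>0$.
As $\rho(S')=1$, formula~\eqref{c1} shows that $-(4K_{S'}+\D')$ is ample. So
$S'$ is a del Pezzo surface with Du Val singularities, of degree $c\le9$. Write
$$
P=h^*(-K_{S'})=g^*P_0-\sum m_jE_j,\qquad \nu=\sum m_j.
$$
Here $m_j\ge0$, and $P_0$ is nef and big. From $P^2=-K_W\cdot P=c$ and
$(4K_W+\D_W)\cdot P<0$ we obtain
\begin{equation}\label{numerics}
-K_S\cdot P_0=c+\nu,\qquad P_0^2=c+\sum m_j^2,\qquad (K_S+N)\cdot P_0<-2\nu.
\end{equation}

The surface $\F_1$ and the two Du Val del Pezzo surfaces of degree~7 each
contain an invariant curve of negative self-intersection. So if $c\ge7$, then
$S'$ is a quadric or a plane. Therefore:
\begin{enumerate}
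\item[$(*)$] if $c\ge7$, then either $c=8$ and $P$ is divisible by~2, or $c=9$
and $P$ is divisible by~3.
\end{enumerate}

By~\eqref{numerics}, $K_S+N$ is not nef. It is non-negative on $(-1)$-curves,
since $N$ is ample. By the cone theorem, either $S=\P^2$ and $\deg N\le2$, or
$S=\F_n$ and $N\cdot f=1$.

Let $S=\P^2$ and $b=\deg P_0$. The last inequality of~\eqref{numerics} gives
$\nu<b$, so $b^2\ge c=3b-\nu>2b$. Hence $c\ge7$ and $3\le b<c/2$. By $(*)$, we
must have $c=9$, $b=3$ and $\nu=0$. Thus $P=g^*(-K_S)$ and $S'=S$. This gives
cases~1 and~2.

Let $S=\F_n$ and $N\sim C_0+af$, where $a\ge n+1$. Put $\alpha=P_0\cdot f\ge1$
and $e=P_0\cdot C_0\ge0$. Then~\eqref{numerics} reads
\begin{gather*}
2(e+\alpha)+n\alpha=c+\nu,\qquad \alpha(2e+n\alpha)=c+\sum m_j^2,\\
e+\alpha\ \ge\ e+(n+2-a)\alpha\ \ge\ 2\nu+1.
\end{gather*}
It follows that $c\ge3\nu+2$, so $\nu\le2$. If $\nu=2$, then $(*)$ gives $c=8$
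and shows that $e$ and $\alpha$ are even, whereas the relations above give
$e+\alpha=5$. Hence $\nu\le1$ and $\sum m_j^2=\nu$. The first two relations now
yield
$$
(\alpha-1)(2e+n\alpha-2)=2.
$$
So $(\alpha,2e+n\alpha)$ is $(2,4)$ or $(3,3)$, and $c+\nu$ is 8 or 9. Applying
$(*)$ again, we find that $\nu=0$, and that $e$ is even if $\alpha=2$. Thus
$S\to S'$ is the morphism defined by $P_0$, and $(n,e,\alpha)$ is one of
$(0,2,2)$, $(1,0,3)$, $(2,0,2)$.

In the first case $S=S'$. Since $\rho(S')=1$, the rulings are exchanged and $N$
has bidegree $(1,1)$. In the other two cases $C_0$ is contracted, and
$(n+2-a)\alpha\ge1$ forces $a=n+1$. This gives cases~3, 4 and~5. The assertion
on $\D'$ follows from Lemma~\ref{disc}.
\end{proof}

We now apply Section~\ref{equation} to $X'/S'$. From here on, $\EE$, $q$,
$\gamma_p$, $\ell$ and $r$ refer to this conic bundle.

\begin{lem}\label{ell}
In cases~1--3 we have $\ell\le0$. In case~4 we have $\ell\le\frac12$. In case~5
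we have $r\in\{1,3\}$ and $\ell\le(1+r)/4$.
\end{lem}

\begin{proof}
We have $\gamma_p=0$ wherever $S\to S'$ is an isomorphism. By Lemma~\ref{RR},
this settles cases~1--3. In case~5, formula~\eqref{c1} gives $\det\EE=\O(-3)$ on
$\P(1,1,2)$, so $r$ is odd. It remains to bound $\gamma_o$ at the image $o$ of
$C_0$: we need $\gamma_o\le1$ in case~4 and $\gamma_o\le\frac12$ in case~5. We
may assume that $q(o)=0$. Let $uQ_1+vQ_2$ be the linear part of $q$.

Consider case~4. If $Q_1$ and $Q_2$ are independent, Lemma~\ref{gamma} gives
$\gamma_o\le1$. Otherwise, after a linear change of coordinates,
$$
q=uQ+v^2R+\cdots,
$$
where the omitted terms have weight $>2$ for the weights $(2,1)$. Use the chart
$u=sv$ of the blowup $S$. There $q/v=sQ+vR+\cdots$, up to terms of order at
least~2 in $s,v$. Since $\D\cdot C_0=4$, the pull-back of $\D'$ is $\D+4C_0$, so
the divisor of $\det(q/v)$ is $\D+C_0$. This divisor contains $C_0$ with
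coefficient 1 or~2, which shows that $Q$ is singular and non-zero. It has
multiplicity at most~3 at the origin, which shows that $\det(sQ+vR)$ is not
identically zero. So $Q$ and $R$ span a pencil containing a smooth conic, and
they are coprime. Lemma~\ref{gamma}, with $e=\delta=2$, gives $\gamma_o\le1$.

Consider case~5, where $u,v$ are coordinates on the double cover of the cone.
The blowup of this cover at the origin is a double cover of a neighborhood of
$C_0$, given by $(s,v)\mapsto(s,v^2)$. Since $\D\cdot C_0=1$, the multiplicity
of $\det q$ at the origin is~1 if $C_0\not\subset\D$, and~3 if $C_0\subset\D$.
As $q(o)=0$, we are in the second situation, and $\det(uQ_1+vQ_2)$ is not
identically zero. The curve $\D-C_0$ is smooth along $C_0$, because $\D$ has at
most double points. Its pull-back to the blowup is the divisor of $\det(q/v)$,
which therefore has multiplicity at most~2 at every point over $o$. If $Q_1$ and
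$Q_2$ were dependent, we could take $Q_2=0$. Then $q/v$ would vanish at
$s=v=0$, giving multiplicity at least~3. So $Q_1$ and $Q_2$ are independent,
hence coprime, and $\gamma_o\le\frac12$.
\end{proof}

\section{Counting anticanonical sections}

We continue to assume that $T$ is a point. We take for $H$ the hyperplane class
of the plane or quadric $S'$. Let $L$ be the ample generator of the group of
invariant Weil divisor classes on $S'$, so that $H=2L$ in case~5 and $H=L$
otherwise. Write
$$
-(4K_{S'}+\D')\sim tL,\qquad \sigma=A^2\cdot H=t\,(L\cdot H).
$$
Proposition~\ref{bases} and Lemma~\ref{ell} give the following values.
$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|ccccc}
\text{case}&1&2&3&4&5\\ \hline
t&2&1&1&1&1\\
\sigma&2&1&2&1&1\\
\text{bound for }\ell&0&0&0&1/2&(1+r)/4
\end{array}
$$

\subsection{The lower bound}

\begin{prop}\label{kappa}
There is a rational number $\kappa\ge0$ such that, on $X'$,
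$$
A^3>-\kappa\sigma\qquad\text{and}\qquad
h^0(A)\ge\chi(A)+\max\{0,\kappa-1\}.
$$
\end{prop}

\begin{proof}
Let $n$ be the least index with $\lambda_n\le0$. By Lemma~\ref{walls}
and~\eqref{mobile}, $A$ is nef and big on $X_n$. By vanishing,
\begin{equation}\label{h0}
h^0(X',A)=h^0(X_n,A)=\chi(X_n,A).
\end{equation}
If $n=0$, we can take $\kappa=0$. Assume that $n>0$. Choose an irreducible curve
$C$ contracted by $X_0\to Z_0$, and put
$$
\kappa=K_{X'}\cdot C=\lambda_0\,(H\cdot C).
$$
Since $H$ is Cartier on $X'$, we have $\kappa\ge\lambda_0>0$.

For $j<n$, let $f_j:X_j\to Z_j$ and $f_j^+:X_{j+1}\to Z_j$ be the two small
contractions. For $m\ge0$, the sheaves $\O(mA)$ have the same direct image under
both. The higher direct images under $f_j^+$ vanish, because $A$ is
$f_j^+$-ample. As the fibers of $f_j$ have dimension at most one, we get
\begin{equation}\label{jump}
\chi(X_{j+1},mA)=\chi(X_j,mA)+\length R^1f_{j*}\O(mA).
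\end{equation}
Letting $m$ grow, we see that $d_j=(A^3)_{X_{j+1}}-(A^3)_{X_j}$ is non-negative.

The class $A+\lambda_jH$ is the pull-back of an ample class on $Z_j$, so it is
represented by a $\Q$-divisor that avoids the exceptional loci. Hence
$A^2\cdot(A+\lambda_jH)$ is the same on $X_j$ and on $X_{j+1}$. In other words,
$A^2\cdot H$ decreases by $d_j/\lambda_j$ at this step. On $X_n$ we have
$A^2\cdot H>0$, since $A$ is nef and big and the members of $|H|$ cover $X_n$.
Therefore $\sum_{j<n}d_j/\lambda_j<\sigma$, and
$$
0<(A^3)_{X_n}=(A^3)_{X'}+\sum_{j<n}d_j<(A^3)_{X'}+\lambda_0\sigma
\le(A^3)_{X'}+\kappa\sigma.
$$
This is the first inequality.

For the second, let $\mathcal G$ be the quotient of $\O_{X'}(A)\otimes\O_C$ by
its torsion. Let $\LL$ be the pull-back of $\mathcal G$ to the normalization of
$C$, again modulo torsion. The singularities of $X'$ are isolated. So if $iA$ is
Cartier, the map $\O(A)^{\otimes i}\to\O(iA)$ is an isomorphism at the generic
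point of $C$, and this gives $\deg\LL\le A\cdot C=-\kappa$. The sheaf
$\mathcal G$ embeds with finite colength in the direct image of $\LL$, so
$$
h^1(\mathcal G)\ge-\chi(\mathcal G)\ge-\chi(\LL)\ge\kappa-1.
$$
Since $R^2f_{0*}$ vanishes on coherent sheaves, $R^1f_{0*}\O(A)$ surjects onto
$H^1(\mathcal G)$. We conclude by~\eqref{h0} and~\eqref{jump}.
\end{proof}

As $\sigma\le2$, the function $-\kappa\sigma/2+\max\{0,\kappa-1\}$ takes its
minimum at $\kappa=1$. The proposition and the definition of $\ell$ thus give
\begin{equation}\label{lower}
h^0(X',A)>3-\frac\sigma2-\ell.
\end{equation}

\subsection{The upper bound}

\begin{prop}\label{upper}
We have $h^0(X',A)\le2$. If equality holds in case~5, then $r\ne3$.
\end{prop}

\begin{proof}
First, $A-L$ is not linearly equivalent to an effective divisor. Indeed,
$A-\epsilon L$ is mobile and $L$ is nef, while
$$
(A-\epsilon L)\cdot(A-L)\cdot L=(t-2-2\epsilon)\,(L^2)_{S'}<0.
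$$
Equivalently, there is no non-zero map $\O_{S'}(L)\to\EE$.

Assume that $h^0(\EE)=h^0(X',A)\ge2$. Let $\EE'\subset\EE$ be the saturation of
the subsheaf generated by the global sections. It is reflexive and invariant,
and $c_1(\EE')=bL$ with $b\ge0$. Its rank is not~3, because $-c_1(\EE)$ is ample
by~\eqref{c1}. Its rank is not~1, because then $b\ge1$ and $\O(L)$ would map to
$\EE$. So $\EE'$ has rank~2.

The quotient $\EE/\EE'$ defines an invariant rational section of $\P(\EE)$,
given by a map $y:\EE\to\O(c_1(\EE)-bL)$. By Lemma~\ref{disc}, this section does
not lie in $X'$. So $q(y)$ is a non-zero section of the class
$$
B+2(c_1(\EE)-bL)=(t-2b)L.
$$
Hence either $b=0$, or we are in case~1 and $b=1$.

Suppose the latter. Then $q(y)$ is a non-zero constant, so $q$ and $y$ vanish
nowhere. Thus $\EE'$ is a subbundle, and the divisor
$X^\flat=\{q=0\}\subset\P(\EE)$ is disjoint from the section $y$. Since $\O(1)$
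does not map to $\EE'$, a non-zero section of $\EE'$ vanishes on a finite scheme
$Z$ and gives an exact sequence
$$
0\to\O_{\P^2}\to\EE'\to I_Z(1)\to0.
$$
The scheme $Z$ is non-empty, for otherwise the sequence would split. We
distinguish two possibilities.

If $\length Z=1$, then $\EE'$ is generated by three global sections. They
generate $\O(\xi)$ on $X^\flat$, so $\xi|_{X^\flat}$ is not big. As $q$ vanishes
nowhere, we have
$$
H^0(X',mA)=H^0(\FF_m)=H^0(X^\flat,m\xi),
$$
and this contradicts~\eqref{mobile}. If $\length Z\ge2$, then
$h^0(\EE)=h^0(\EE')\le2$, as required.

Suppose now that $b=0$. Two generically independent sections $s_1,s_2$ then give
an isomorphism $\O^{\oplus2}\cong\EE'$. So $h^0(\EE)=2$ and $y=s_1\wedge s_2$.
In case~5, $q(y)$ is a non-zero form of degree~1 on $\P(1,1,2)$, so it vanishes
to order exactly~1 at the origin of the double cover. If $r=3$, then $s_1$ and
$s_2$ vanish at that point, being invariant under the covering involution. Then
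$q(y)$ vanishes there to order at least~4, a contradiction.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorems A and B}

Let $X'/S'$ be square birational to $X/S$. We claim that no link from $X'/S'$
takes place over a point. In cases~1--4 of Proposition~\ref{bases}, and in
case~5 with $r=1$, the table and~\eqref{lower} give $h^0(X',A)>2$. In case~5
with $r=3$, they give $h^0(X',A)>\frac32$. Both conclusions contradict
Proposition~\ref{upper}. So every non-square link from $X'/S'$ is as in
Proposition~\ref{curve}.

Let $\chi$ be a birational map from $X$ to a Mori fiber space, and write it as a
composition of links $\chi_n\circ\dots\circ\chi_1$. We construct inductively
$\psi_i\in\Bir^G(X)$ such that
$\phi_i=\chi_i\circ\dots\circ\chi_1\circ\psi_i$ is a square map to a conic
bundle, starting from $\psi_0=\mathrm{id}$. If $\chi_{i+1}$ is square, we put
$\psi_{i+1}=\psi_i$. Otherwise $\chi_{i+1}\circ\beta$ is square for a Bertini
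involution $\beta$, and we put
$$
\psi_{i+1}=\psi_i\circ\phi_i^{-1}\circ\beta\circ\phi_i.
$$
Then $\phi_{i+1}=\chi_{i+1}\circ\beta\circ\phi_i$ is square. This proves
Theorem~A.

Taking $\chi\in\Bir^G(X)$ gives the assertion on generators. By
Proposition~\ref{curve}, the second alternative can occur only if $S$ is a
$\P^1$-bundle and $\D$ has degree~7 on its fibers. This proves Theorem~B.

\subsection{Proof of Corollary C}

The singularities of $X_{a,F}$ are isolated and of type $cA$, hence terminal.
The only irreducible curve of $\P^2$ with reducible preimage is $\D=\{F=0\}$,
and the two components $x=\pm\sqrt a\,y$ are exchanged by $\Gamma$ in both
situations. So the invariant Weil divisor classes are spanned over $\Q$ by the
canonical class and the pull-back of a line. Hence $X_{a,F}\to\P^2$ is a conic
bundle in our sense, and Theorem~B applies. The last assertions of C1 and C2
hold because $\P^3$, with any regular action of $G$, is a Mori fiber space over
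a point.

\subsection{Proof of Proposition D}

Let $D_i=\{t_0a_i+t_1b_i=0\}$, for $i=1,2,3$, be general divisors of bidegrees
$(1,1)$, $(1,1)$, $(1,3)$ in $\P^1\times\P^2$. The classes $D_i+D_j$ are
divisible by~2. So there is a normal $(\Z/2)^2$-cover
$\phi:X\to\P^1\times\P^2$ branched along the $D_i$, with three different inertia
groups. It is smooth except for points of type $\frac12(1,1,1)$ over the seven
points of $D_1\cap D_2\cap D_3$. Moreover,
$-K_X\equiv\frac12\phi^*\O(1,1)$ is ample.

Let $M_1,M_2,M_3$ be the signed maximal minors of the matrix with rows
$(a_i,b_i)$. They define smooth plane curves of degrees $4,4,2$. Since
$\sum M_i(t_0a_i+t_1b_i)=0$, the projection $X\to\P^2$ is, outside a finite set,
the family of conics
$$
M_1x_1^2+M_2x_2^2+M_3x_3^2=0.
$$
Its discriminant $M_1M_2M_3=0$ has degree~10 and at most triple points.

Let $\{i,j,h\}=\{1,2,3\}$. At a point where $a_h=b_h=0$, the minors $M_i,M_j$
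are local coordinates and $M_h\ne0$. So $M_jM_h$ has a simple zero on the curve
$M_i=0$, and the preimage of this curve is irreducible. It follows that the
class group of $X$ has rank~2, and is spanned over $\Q$ by pull-backs from
$\P^1\times\P^2$. Thus $X$ is a $\Q$-factorial terminal Fano threefold of Picard
number~2. Both projections have connected fibers, so both are Mori fiber spaces.

\begin{thebibliography}{99}

\bibitem{BP} O.~Benoist and A.~Pirutka,
\emph{On the rationality of some real threefolds}, preprint, 2024.

\bibitem{BCZ} G.~Brown, A.~Corti and F.~Zucconi,
\emph{Birational geometry of 3-fold Mori fibre spaces},
The Fano Conference, Univ. Torino, 2004, 235--275; arXiv:math/0307301.

\bibitem{CKPZ} L.~F.~Cavenaghi, L.~Katzarkov, D.~Pomerleano and Z.~Zhang,
\emph{An atomic approach to Shokurov's conic-bundle conjecture},
arXiv:2610.41174.

\bibitem{Co95} A.~Corti,
\emph{Factoring birational maps of threefolds after Sarkisov},
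J. Algebraic Geom. \textbf{4} (1995), 223--254.

\bibitem{Co00} A.~Corti,
\emph{Singularities of linear systems and 3-fold birational geometry},
Explicit birational geometry of 3-folds, London Math. Soc. Lecture Note Ser.
\textbf{281}, Cambridge Univ. Press, 2000, 259--312.

\bibitem{HM} C.~D.~Hacon and J.~McKernan,
\emph{The Sarkisov program}, J. Algebraic Geom. \textbf{22} (2013), 389--405.

\bibitem{Is96} V.~A.~Iskovskikh,
\emph{Factorization of birational maps of rational surfaces from the viewpoint
of Mori theory}, Russian Math. Surveys \textbf{51} (1996), 585--652.

\bibitem{JPR} P.~Jahnke, T.~Peternell and I.~Radloff,
\emph{Threefolds with big and nef anticanonical bundles II},
Cent. Eur. J. Math. \textbf{9} (2011), 449--488.

\bibitem{KMM} Y.~Kawamata, K.~Matsuda and K.~Matsuki,
\emph{Introduction to the minimal model problem},
Adv. Stud. Pure Math. \textbf{10}, North-Holland, 1987, 283--360.

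\bibitem{KM} J.~Koll\'ar and S.~Mori,
\emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem{MP} S.~Mori and Yu.~Prokhorov,
\emph{On $\Q$-conic bundles},
Publ. Res. Inst. Math. Sci. \textbf{44} (2008), 315--369.

\bibitem{Pr18} Yu.~Prokhorov,
\emph{The rationality problem for conic bundles},
Russian Math. Surveys \textbf{73} (2018), 375--456; arXiv:1712.05564.

\bibitem{Pr21} Yu.~Prokhorov,
\emph{Equivariant minimal model program},
Russian Math. Surveys \textbf{76} (2021), 461--542.

\bibitem{PS} Yu.~Prokhorov and V.~V.~Shokurov,
\emph{Tetragonal conic bundles}, arXiv:2611.09365.

\bibitem{Sa80} V.~G.~Sarkisov,
\emph{Birational automorphisms of conic bundles},
Math. USSR-Izv. \textbf{17} (1981), 177--202.

\bibitem{Sa82} V.~G.~Sarkisov,
\emph{On conic bundle structures},
Math. USSR-Izv. \textbf{20} (1983), 355--390.

\bibitem{SC} V.~V.~Shokurov and S.~R.~Choi,
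\emph{Geography of log models: theory and applications},
Cent. Eur. J. Math. \textbf{9} (2011), 489--534.

\end{thebibliography}

\end{document}
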